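\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\TV}{\operatorname{TV}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{Deterministic Minimum Cost Flow in Nearly-Linear Time\\ on Non-Sparse Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic algorithm for exact maximum flow and minimum cost flow in directed graphs. For every fixed $\epsilon>0$, on a graph with $n$ vertices, $m$ arcs and polynomially bounded integer data, it runs in $\Ot(m)+O(n^{1+\epsilon})$ time. This is nearly-linear whenever $m\ge n^{1+\Omega(1)}$. The previous deterministic bound was $m^{1+o(1)}$, and nearly-linear time was known only with randomization.

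The main ingredient is an asynchronous Peaceman--Rachford iteration in which each edge has its own clock, and doubles its rate when its messages grow too large. It reduces minimum cost flow on any graph, deterministically and in nearly-linear time, to building $O(\log^2 n)$ static congestion approximators. We also build such approximators deterministically, with polylogarithmic quality, within the stated time.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Computing a maximum flow, or more generally a cheapest flow that meets given demands, has been a test case for algorithmic ideas since the work of Ford and Fulkerson \cite{FF56}. The natural target is a running time within logarithmic factors of the number of arcs.\footnote{$\Ot(\cdot)$ hides powers of $\log n$. Their exponents may depend on $\epsilon$ and on the exponent that bounds the input numbers.}

This target was first reached for approximate flows in undirected graphs. Christiano et al.\ \cite{CKMST11} computed such flows in $\Ot(m^{4/3})$ time, for fixed accuracy, by averaging electrical flows. Miller and Peng \cite{MP13} lowered the exponent to $6/5$ on graphs with good separators. Their method updates two layers of weights at different frequencies and uses sparsifiers to make the frequent updates cheap. They asked about speedups on general graphs. Congestion approximators soon gave almost-linear \cite{She13,KLOS14} and then nearly-linear time \cite{Pen16} on all undirected graphs.

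Exact flows in directed graphs took longer. Van den Brand et al.\ \cite{BLL21} obtained $\Ot(m+n^{1.5})$ time, and Chen et al.\ \cite{CKL22} obtained $m^{1+o(1)}$. Very recently Wice \cite{Wic26} reached $\Ot(m)$ expected time. All three algorithms are randomized.

The best deterministic algorithms take $m^{1+o(1)}$ time \cite{BCK23,BCK24,LW26}, with an overhead that exceeds every power of $\log n$. To our knowledge, deterministic nearly-linear time was not known at any density for general maximum flow or minimum cost flow. The closest result is the deterministic $\Ot(n^2)$ algorithm of Bernstein et al.\ \cite{BBL25} for vertex capacities. We obtain nearly-linear time at every polynomial density.

\begin{theorem}
\label{thm:main}
Fix $\epsilon>0$. Given a directed graph with $n$ vertices and $m\le n^{O(1)}$ arcs, whose capacities, costs and demands are integers of absolute value $n^{O(1)}$, a deterministic algorithm finds an integral minimum cost flow, or reports that the demands cannot be met, in $\Ot(m)+O(n^{1+\epsilon})$ time.
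\end{theorem}

Maximum flow, bipartite matching, assignment and the transportation problem are special cases. The theorem does not settle the sparse case: when $m=n^{1+o(1)}$, the earlier deterministic bound is still the best one.

We use the outer loop of Wice's algorithm. It follows the central path in long steps, and writes the change of potentials in one step as a combination of the cuts of a static congestion approximator. The coefficients have small $\ell_1$ norm, although a few of them can be huge. Wice's algorithm needs randomness twice: to find the coefficients by accelerated coordinate descent, and to build the cuts. We replace both parts.

To find the coefficients we look for a fixed point of two alternating reflections, as in Peaceman--Rachford splitting \cite{PR55,LM79}. Jiang, Kyng and Z\"ocklein \cite{JKZ26} recently used a related fixed point equation, also with an $\ell_1$-bounded solution, for dense linear programs. They solve it by random coordinate updates. Our schedule is deterministic. Each edge averages its incoming messages over a window, and halves the window when the messages become large. The analysis borrows the view of messages as waves that carry energy, which comes from wave digital filters and from control with delays \cite{Fet86,NS91}. The new point is that every halving discards enough energy to pay for the higher update rate. One inequality then bounds both the error and the running time.

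To build the cuts we use the deterministic expander decompositions of \cite{CGL20,LS21}. At polylogarithmic quality these cost $n^{\delta}$ per edge, for a constant $\delta>0$. We show that it suffices to run them on graphs with about $n^{1+\delta}$ edges in total.

Section~\ref{sec:background} fixes notation and states the results that we cite. Section~\ref{sec:overview} states the guarantees of the components and derives Theorem~\ref{thm:main}. The outer loop is analyzed in Section~\ref{sec:using} and the iteration in Section~\ref{sec:recenter}. Section~\ref{sec:comments} discusses what remains open. The cuts are built in Appendices~\ref{sec:basis} and~\ref{sec:sparsify}, and rounding errors are treated in Appendix~\ref{sec:precision}.

\section{Background and Notations}
\label{sec:background}

The letters $n$ and $m$ always refer to the input graph, and \emph{polynomially bounded} means at most $n^{O(1)}$ in absolute value. Running times are for a word RAM with $O(\log n)$-bit words. Graphs may have parallel edges.

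\subsection{Total Variation and Cut Bases}

For an undirected graph $G=(V,E)$ with positive edge weights $w$, a vector $x\in\R^V$ and a set $S\subseteq V$, let
\[
\TV_G(x)=\sum_{e=uv\in E}w_e\,|x(u)-x(v)|,
\qquad
\capa_G(S)=\TV_G(\one_S).
\]
We drop the subscript when the graph is clear, and write $x(S)=\sum_{v\in S}x(v)$.

\begin{definition}
\label{def:basis}
A $(\Gamma,h)$-\textbf{cut basis} of a connected graph $G$ is a list $\cS$ of nonempty proper subsets of $V$ such that each vertex lies in at most $h$ of them, and each $x\in\R^V$ can be written as
\[
x=\text{constant}+\sum_{S\in\cS}z_S\one_S
\qquad\text{with}\qquad
\sum_{S\in\cS}\capa(S)\,|z_S|\le\Gamma\,\TV(x).
\]
It is represented by listing the sets that contain each vertex.
\end{definition}

The vectors $\one_S$ need not be independent. This is the dual form of a congestion approximator of quality $\Gamma$, as in \cite[Lemma 3.2]{Wic26}.

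\subsection{Minimum Cost Flow}

Arc $i$ has capacity $u_i\ge1$ and cost $c_i$. Vertex $v$ requires net inflow $b_v$, and $\sum_v b_v=0$. Loops can be settled separately, so we assume that there are none. We put the instance in the form used in \cite{Wic26}.

Let $g_v$ be $2b_v$ minus the net inflow at $v$ when all arcs are saturated. Add a root $r$. For each $v$, add an arc $r\to v$ of capacity $1+\max(g_v,0)$ and an arc $v\to r$ of capacity $1+\max(-g_v,0)$. The flow that fills half of every arc is now feasible. Give each root arc the cost $1+2\sum_i u_i|c_i|$, where the sum is over the original arcs. An integral optimum then avoids the root arcs exactly when the original instance is feasible.

Next replace each arc $i=(v,v')$, including the root arcs, by a \emph{private vertex} with supply $u_i$ and two uncapacitated outgoing edges. The edge to $v'$ has cost $c_i$ and carries the flow of the arc. The edge to $v$ has cost $0$ and carries the unused capacity. The demand of $v$ increases by $u_i$.

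We call the result the \textbf{split network}. It is connected and has $k=2(m+2n)$ edges. Write $c$ for its edge costs, $d$ for its demands, and $(Bx)_e=x(\text{head of }e)-x(\text{tail of }e)$. The problem is to minimize $c^Tf$ subject to $B^Tf=d$ and $f\ge0$.

\subsection{The Central Path}

For $\tau\ge0$, let $f^\tau$ minimize $\tau c^Tf-\sum_e\ln f_e$ over the feasible flows. It exists and is unique, because the feasible set is bounded and contains a positive flow. The \emph{slacks} of vertex potentials $Y$ at parameter $\tau$ are $s=\tau c-BY$. By the optimality conditions, some potentials have the \emph{central slacks} $s^\tau_e=1/f^\tau_e$.

For positive numbers, and for positive vectors, let
\[
\Delta(a,b)=\frac ab+\frac ba-2,
\qquad
J(s,s')=\sum_e\Delta(s_e,s'_e).
\]
Expanding $(2+\Delta(a,b))(2+\Delta(b,c))$ gives $4+\Delta(a,c)+\Delta(ac,b^2)$. Since $\Delta\ge0$,
\begin{equation}
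\label{eq:triangle}
\Delta(a,c)\le2\Delta(a,b)+2\Delta(b,c)+\Delta(a,b)\Delta(b,c).
\end{equation}

\subsection{Expander Decompositions}

\begin{definition}
Let $\mu\in\R_{\ge0}^V$. A partition $\cD$ of $V$ is an $(\eta,\kappa)$-\textbf{decomposition} of $(G,\mu)$ if the edges between different parts have total weight at most $\eta\,\mu(V)$, and every $x\in\R^V$ satisfies
\[
\sum_{D\in\cD}\ \min_{y\in\R}\sum_{v\in D}\mu(v)\,|x(v)-y|\le\kappa\,\TV_G(x).
\]
We call a minimizing $y$ the \emph{center} of $x$ on $D$.
\end{definition}

\begin{theorem}[Li and Saranurak \cite{LS21}, extending \cite{CGL20}]
\label{thm:decomp}
Fix $\delta>0$. Let $G$ have $N\le n^{O(1)}$ vertices and edges, let its weights and $\mu$ be polynomially bounded integers, and let $0<\eta\le1$. In $O(Nn^\delta)$ deterministic time one can partition $V$ so that the edges between parts have weight at most $\eta\,\mu(V)$, and in each part $D$ the edges between any $X\subseteq D$ and $D\setminus X$ have weight at least $\psi\min(\mu(X),\mu(D\setminus X))$. Here $\psi=\eta/\log^{O(1)}n$.
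\end{theorem}

Such a partition is an $(\eta,1/\psi)$-decomposition. Indeed, if $y$ is a $\mu$-median of $x$ on $D$, then $\sum_{v\in D}\mu(v)|x(v)-y|$ is the integral of $\min(\mu(X),\mu(D\setminus X))$ over the level sets $X=\{v\in D:x(v)>\lambda\}$. The integral of their cut weights inside $D$ is $\TV_{G[D]}(x)$.

\begin{theorem}[\cite{BCK23}]
\label{thm:mincut}
A minimum $s$-$t$ cut in a network with $N$ vertices and arcs, and integer capacities at most $N^{O(1)}$, can be found deterministically in $N^{1+o(1)}$ time.
\end{theorem}

\begin{fact}[\cite{GG81}; see \cite{CGL20} for all sizes]
\label{fact:expander}
There is a constant $d_0$ such that for every $N\ge1$ one can build, in $O(N)$ deterministic time, a $d_0$-regular multigraph on $N$ vertices in which at least $|X|$ edges leave each set $X$ of at most $N/2$ vertices. Loops count twice in the degree.
\end{fact}

This form follows from any bounded-degree expander by repeating each edge an even number of times and padding with loops.

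\section{Overview of Our Algorithms}
\label{sec:overview}

The intermediate problem is to move closer to the central slacks, starting from an error that can be as large as $\Theta(k)$. At that distance a single slack may be wrong by a factor of order $k$.

\begin{definition}
\label{def:recenter}
A \textbf{recentering problem} consists of a parameter $\tau$, a number $0<t\le1$, and potentials whose slacks $s$ are positive and satisfy $J(s,s^\tau)\le4kt^2$. The potentials, $\tau$, $1/t$, the slacks and their inverses are polynomially bounded. A solution is a vector of potentials whose slacks $s'$ are positive and satisfy $J(s',s^\tau)\le kt^2$.
\end{definition}

The following reduction is essentially that of \cite{Wic26}. We include its short proof in Section~\ref{sec:using}.

\begin{lemma}
\label{lem:outer}
A minimum cost flow can be computed deterministically by solving $O(\log^2n)$ recentering problems, with $\Ot(m+n)$ additional time.
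\end{lemma}

Our main technical result, proved in Section~\ref{sec:recenter}, is that one cut basis suffices for recentering. It makes no assumption on density.

\begin{theorem}
\label{thm:recenter}
Suppose we are given a recentering problem, polynomially bounded integers $\Gamma,h$, and a $(\Gamma,h)$-cut basis of the split network for edge weights $w_e\in[\frac1{2s_e},\frac1{s_e}]$. Then \textsc{Recenter} solves the problem deterministically in $O(k(\Gamma+h)^2h\log^3n)$ time.
\end{theorem}

It remains to find cut bases. The bottom-up method of \cite{LRW25,FLL26}, run with the deterministic tools above, gives the following. Appendix~\ref{sec:basis} has a direct proof.

\begin{lemma}
\label{lem:basis}
Fix $\delta>0$. Given a connected graph with $N\le n^{O(1)}$ vertices and edges, where $N\ge n$, and polynomially bounded integer weights, a cut basis with $\Gamma=\log^{O(1)}n$ and $h=O(\log n)$ can be computed deterministically in $\Ot(Nn^\delta)$ time.
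\end{lemma}

Applied to the input graph, this would cost $mn^\delta$. So we first replace the graph by a union of stars, as described in Appendix~\ref{sec:sparsify}.

\begin{lemma}
\label{lem:sparsify}
Fix $\delta>0$. Let $G=(V,E)$ be connected, with $O(n)$ vertices, $O(m+n)$ edges, and weights that are powers of two in $[1,n^{O(1)}]$. In $\Ot(m+n^{1+2\delta})$ deterministic time we can compute a connected graph $\tilde G$ on a superset of $V$, with $O(n\log^2n)$ edges and polynomially bounded integer weights, such that for every $x\in\R^V$:
\begin{enumerate}
\item every extension $\tilde x$ of $x$ satisfies $\TV_G(x)\le\TV_{\tilde G}(\tilde x)$;
\item some extension $\tilde x$ of $x$ satisfies $\TV_{\tilde G}(\tilde x)\le\log^{O(1)}n\cdot\TV_G(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:outer} and Theorem~\ref{thm:recenter}, it suffices to build a cut basis with polylogarithmic $\Gamma$ and $h$ for each recentering problem. Round each $1/s_e$ down to a power of two. Scaling all weights does not affect Definition~\ref{def:basis}, so we may assume that they lie in $[1,n^{O(1)}]$.

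Call the other end of the heavier edge at a private vertex its \emph{anchor}. Contracting all private vertices into their anchors gives a graph $G$ on $n+1$ vertices, in which each arc has the weight of its lighter edge. Compute $\tilde G$ by Lemma~\ref{lem:sparsify} and a cut basis of $\tilde G$ by Lemma~\ref{lem:basis}. Intersect its sets with $V(G)$ and drop the trivial ones. Part 1 of Lemma~\ref{lem:sparsify} gives $\capa_G(S\cap V(G))\le\capa_{\tilde G}(S)$. Representing the extension from Part 2 therefore shows that we have a $(\Gamma,h)$-cut basis of $G$ with polylogarithmic parameters.

Add to each set the private vertices anchored in it, which preserves its capacity. Also add every private vertex as a singleton set. For $x$ on the split network, the restriction to $G$ has total variation at most $\TV(x)$. Its representation gives each private vertex the value of its anchor. Correcting these values with the singletons costs at most $2\TV(x)$, because the capacity of a singleton is at most twice the weight of its heavier edge. We obtain a $(\Gamma+2,h+1)$-cut basis of the split network in $\Ot(m+n^{1+2\delta})$ time. Take $\delta=\epsilon/3$.
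\end{proof}

An example shows why the clocks in \textsc{Recenter} matter. Suppose that the fixed point has $k$ coordinates of size $1$ and one of size $k$. The usual error bound after $R$ synchronous rounds is the squared $\ell_2$ norm divided by $R$, which is about $k^2/R$. Reducing it below $k$ takes about $k$ rounds, each of cost $k$. If the large coordinate is instead updated $k$ times per round, its share of the bound drops to $k/R$, and the cost of a round only doubles. In general each coordinate should run at a rate proportional to its size, so that the total rate is the $\ell_1$ norm. We do not know the sizes, and the algorithm has to discover suitable rates as it runs.

\section{Using Recentering}
\label{sec:using}

The only property of the central path that we need is orthogonality: the difference of two feasible flows is orthogonal to every vector $BY$.

\begin{proof}[Proof of Lemma~\ref{lem:outer}]
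Let $C=1+\sum_iu_i|c_i|$, summed over all arcs including the root arcs. We keep potentials with positive slacks $s$, and enter each value of $\tau$ with $J(s,s^\tau)\le4k$. Recentering with $t=1,\frac12,\frac14,\dots$ gives $J(s,s^\tau)\le1$ after $O(\log n)$ calls. We then double both $\tau$ and the potentials, which doubles $s$.

Start at a power of two $\tau\in(\frac1{2C},\frac1C]$, with potential $2/u_i$ at the private vertex of arc $i$ and $0$ elsewhere. The flow $f^0$ is the half-capacity flow, so these potentials have slacks $s=s^0+\tau c$. Hence $|s_e/s^0_e-1|\le\frac12$ and $\Delta(s_e,s^0_e)\le\frac12$. By orthogonality,
\[
J(s^0,s^\tau)=(f^0-f^\tau)^T(s^\tau-s^0)=\tau c^T(f^0-f^\tau)\le1.
\]
Inequality~\eqref{eq:triangle} gives $J(s,s^\tau)\le k+\frac52\le4k$.

For the doubling step, orthogonality gives $(f^\tau-f^{2\tau})^T(2s^\tau-s^{2\tau})=0$. That is,
\[
\sum_e\left(\frac{s^{2\tau}_e}{s^\tau_e}+\frac{2s^\tau_e}{s^{2\tau}_e}\right)=3k,
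\]
so $J(2s^\tau,s^{2\tau})\le k$. Since $J(2s,2s^\tau)\le1$, inequality~\eqref{eq:triangle} gives $J(2s,s^{2\tau})\le2+3k\le4k$.

We stop doubling when $\tau\ge4k$, after $O(\log n)$ values of $\tau$. The central slacks and their inverses are polynomially bounded throughout. Indeed, $f^\tau$ is bounded by the capacities, while $f^0\ge\frac12$ and
\[
(f^0)^Ts^\tau=k+\tau c^T(f^0-f^\tau)\le k+\tau C.
\]
Our slacks are within a factor $4k+2$ of the central ones. As the network is connected, the potentials are also polynomially bounded once we shift them to vanish at the root.

For any feasible $f$ we have $\tau c^T(f^\tau-f)=(f^\tau-f)^Ts^\tau\le k$. So the last $f^\tau$ costs at most $\frac14$ more than the optimum. With $O(\log n)$ further recentering calls, the numbers $1/s_e$ approximate $f^\tau_e$ within any desired inverse polynomial. Read off the arc flows, round them to $O(\log n)$ binary digits, and cancel the remaining imbalance at each vertex $v$ on the arc $r\to v$. Every entry of $f^\tau$ is at least $n^{-O(1)}$. For sufficient accuracy the result is therefore feasible, and it costs at most $\frac12$ more than the optimum.

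Finally, remove the fractional digits one at a time, starting from the last. The demands are integers, so the arcs whose last digit is $1$ form a subgraph with even degrees. Split it into cycles, ignoring directions. Around each cycle push one unit of that digit, in a direction that does not increase the cost. This respects the integer capacities and takes $O(k)$ time per digit. The final flow is integral and within $\frac12$ of the optimal cost, so it is optimal.
\end{proof}

\section{Recentering by Asynchronous Reflections}
\label{sec:recenter}

Fix a recentering problem and a cut basis $\cS$ as in Theorem~\ref{thm:recenter}. This section uses exact arithmetic.

Adding $x$ to the potentials multiplies the slack of $e$ by $1-(Bx)_e/s_e$. Let $x^*$ be a change that leads to the central slacks, and put $q_e=(Bx^*)_e/s_e<1$. For $p<1$ define
\[
j(p)=\frac p{1-p},
\qquad
J_e(p)=\Delta(1-p,1-q_e)=(p-q_e)\bigl(j(p)-j(q_e)\bigr).
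\]
Thus $J_e(p)$ is the error on $e$ when its slack is multiplied by $1-p$. It is convex and nonnegative, and $\sum_eJ_e(0)\le4kt^2$.

A \emph{line} is a pair $(e,S)$ such that $S\in\cS$ contains exactly one endpoint of $e$. Edge $e$ has $\ell_e\le2h$ lines, and every edge and every set has at least one. Put
\[
M_{eS}=\frac{(B\one_S)_e}{s_e},
\qquad
\rho_S=d(S)-\sum_eM_{eS}.
\]
Sums over $e$ for a fixed $S$, or over $S$ for a fixed $e$, range over lines.

Let $\alpha$ be a vector indexed by the lines, and let $\alpha_e$ be its restriction to the lines of $e$. We pass $\alpha$ through two maps. First, each edge computes
\begin{equation}
\label{eq:edge}
\text{the unique $p_e<1$ with }\ p_e+\ell_e\,j(p_e)=\sum_S\alpha_{eS},
\qquad
\beta_{eS}=\alpha_{eS}-2j(p_e).
\end{equation}
The solution exists because $p+\ell_ej(p)$ increases from $-\infty$ to $\infty$ on $p<1$. Then each set computes
\begin{equation}
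\label{eq:set}
z_S=\frac{\rho_S+\sum_eM_{eS}\beta_{eS}}{\sum_eM_{eS}^2},
\qquad
\gamma_{eS}=2M_{eS}z_S-\beta_{eS}.
\end{equation}

\begin{lemma}
\label{lem:maps}
Let $\Lambda=16(\Gamma+h)$. There is a vector $\alpha^*$ with $\|\alpha^*\|_1\le\Lambda kt$ such that for every $\alpha$:
\begin{enumerate}
\item $\|\beta_e\|_2\le\|\alpha_e\|_2$ for every edge $e$;
\item $\|\alpha-\alpha^*\|_2^2-\|\gamma-\alpha^*\|_2^2=4\sum_eJ_e(p_e)$;
\item $\sum_SM_{eS}z_S-p_e=\frac12\sum_S(\gamma_{eS}-\alpha_{eS})$ for every edge $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z^*$ be the coefficients of $x^*$ given by Definition~\ref{def:basis}, and set
\[
\alpha^*_{eS}=M_{eS}z^*_S+j(q_e).
\]
The numbers $q_e$ and $j(q_e)$ have the same sign, and $q_ej(q_e)=j(q_e)-q_e=J_e(0)$. Hence $(|q_e|+|j(q_e)|)^2=J_e(0)^2+4J_e(0)$. By the Cauchy--Schwarz inequality,
\[
\sum_e\bigl(|q_e|+|j(q_e)|\bigr)\le\sum_e\Bigl(J_e(0)+2\sqrt{J_e(0)}\Bigr)\le4kt^2+4kt\le8kt.
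\]
Since $w_e\le1/s_e\le2w_e$,
\[
\sum_{(e,S)}|M_{eS}z^*_S|\le2\sum_S\capa(S)|z^*_S|\le2\Gamma\,\TV(x^*)\le2\Gamma\sum_e|q_e|.
\]
Together with $\ell_e\le2h$, these give the bound on $\|\alpha^*\|_1$.

Now run the maps on $\alpha^*$. We have $\sum_SM_{eS}z^*_S=q_e$, so \eqref{eq:edge} gives $p_e=q_e$ and $\beta^*_{eS}=M_{eS}z^*_S-j(q_e)$. The central flow is $f^\tau_e=(1+j(q_e))/s_e$. Its net inflow into $S$ is $d(S)$, which says that $\sum_eM_{eS}j(q_e)=\rho_S$. So \eqref{eq:set} returns $z^*$ and $\gamma^*=\alpha^*$.

For two inputs $\alpha,\alpha'$, write $j_e=j(p_e)$ and $j'_e=j(p'_e)$. Then \eqref{eq:edge} gives
\begin{align*}
\|\alpha_e-\alpha'_e\|_2^2-\|\beta_e-\beta'_e\|_2^2
&=4(j_e-j'_e)\sum_S(\alpha_{eS}-\alpha'_{eS})-4\ell_e(j_e-j'_e)^2\\
&=4(j_e-j'_e)(p_e-p'_e).
\end{align*}
Taking $\alpha'=0$, for which $\beta'=0$, proves Part 1. On the lines of $S$, the map $\beta\mapsto\gamma$ is affine, and its linear part is the reflection in the span of $(M_{eS})_e$. Thus $\|\gamma-\alpha^*\|_2=\|\beta-\beta^*\|_2$, and taking $\alpha'=\alpha^*$ proves Part 2. Part 3 holds because $M_{eS}z_S=(\gamma_{eS}+\beta_{eS})/2$ and $p_e=\sum_S(\alpha_{eS}+\beta_{eS})/2$.
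\end{proof}

The synchronous iteration would repeat $\alpha\leftarrow\gamma$. In our version, edge $e$ holds $\alpha_e$ fixed during a \emph{window} of $T_e$ steps, and then replaces it by the average of $\gamma_e$ over that window. Let $H=O(\log n)$ be the least positive integer with $2^{H-1}\ge13H\Lambda k$. Let $T_0$ be the least power of two that is at least $k(2^H+\Lambda)$, and put
\[
\theta=tT_0,\qquad R=64H\Lambda.
\]
Figure~\ref{fig:recenter} describes the algorithm step by step. The implementation will do work only when a window ends.

\begin{figure}[ht]
\hrule\smallskip
\textsc{Recenter}

\underline{Input:} a recentering problem and a $(\Gamma,h)$-cut basis.

\underline{Output:} potentials with error at most $kt^2$.
\begin{enumerate}
\item For every edge $e$, set $T_e\leftarrow T_0$ and $\alpha_e\leftarrow0$, and start a window.
\item Repeat for $RT_0$ steps. Compute $p,\beta,z,\gamma$ from $\alpha$ by \eqref{eq:edge} and \eqref{eq:set}. Then, for each edge $e$, let $Q_e$ be the sum of $\gamma_e$ over its current window, including this step. Say that $e$ \emph{overflows} if
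\begin{enumerate}
\item[(i)] for some line $(e,S)$, the sum of $|M_{eS}z_S|$ over the window is at least $\theta$, or
\item[(ii)] the window has $T_e$ steps and $\|Q_e\|_2>\theta$.
\end{enumerate}
If $e$ overflows, set $T_e\leftarrow T_e/2$ and $\alpha_e\leftarrow0$, and start a new window. Otherwise, if the window has $T_e$ steps, set $\alpha_e\leftarrow Q_e/T_e$ and start a new window.
\item Let $\bar z$ be the average of $z$ over all steps. Add $\frac{31}{32}\sum_S\bar z_S\one_S$ to the potentials and return them.
\end{enumerate}
\hrule
\caption{Recentering with a separate clock for each edge.}
\label{fig:recenter}
\end{figure}

Call an initial run of steps \emph{admissible} if no edge has overflowed $H$ times before the last step of the run begins. An \emph{epoch} of $e$ is a maximal interval of the run during which $T_e$ is constant. In an admissible run each edge has at most $H$ epochs. The next lemma compares what an edge receives during an epoch with what it passes on.

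\begin{lemma}
\label{lem:epoch}
Consider an epoch of $e$ in an admissible run, with $T_e=T$. Summing over its steps:
\begin{enumerate}
\item $\bigl|\sum(\gamma_{eS}-\alpha_{eS})\bigr|\le6\theta$ for each line $(e,S)$;
\item $\sum\bigl(\|\gamma_e\|_2^2-\|\alpha_e\|_2^2\bigr)$ is nonnegative, and is at least $\theta^2/T$ if the epoch ends with an overflow.
\end{enumerate}
\end{lemma}

\begin{proof}
Test (ii) and Part 1 of Lemma~\ref{lem:maps} ensure that every edge satisfies, at all times,
\begin{equation}
\label{eq:held}
\|\beta_e\|_2\le\|\alpha_e\|_2\le\theta/T_e.
\end{equation}
Part 2 of that lemma gives $\|\gamma\|_2\le\|\alpha\|_2+2\|\alpha^*\|_2$. So in each step of an admissible run,
\begin{equation}
\label{eq:step}
|M_{eS}z_S|=\tfrac12|\gamma_{eS}+\beta_{eS}|\le\|\alpha\|_2+\|\alpha^*\|_2\le k2^Ht+\Lambda kt\le\theta.
\end{equation}
By test (i), the sum of $|M_{eS}z_S|$ over a window is therefore at most $2\theta$. With \eqref{eq:held}, the sum of $|\gamma_{eS}|$ over a window is at most $5\theta$.

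Let $W_1,\dots,W_a$ be the windows of the epoch. All but the last have exactly $T$ steps. Let $Q_i$ be the sum of $\gamma_e$ over $W_i$, and let $Q_0=0$. During $W_i$ we have $\alpha_e=Q_{i-1}/T$. Hence
\[
\sum(\gamma_e-\alpha_e)=Q_a+\Bigl(1-\frac{|W_a|}T\Bigr)Q_{a-1}.
\]
The entries of $Q_a$ are at most $5\theta$ in absolute value, and those of $Q_{a-1}$ at most $\theta$. This proves Part 1.

For $i<a$, the Cauchy--Schwarz inequality gives
\[
\sum_{W_{i+1}}\|\alpha_e\|_2^2\le\frac{\|Q_i\|_2^2}T\le\sum_{W_i}\|\gamma_e\|_2^2.
\]
So the sum in Part 2 is at least $\sum_{W_a}\|\gamma_e\|_2^2\ge0$. If test (i) ends the epoch, then $\sum_{W_a}|\gamma_{eS}|\ge2\theta-\theta$ for the line concerned. If test (ii) ends it, then $\|Q_a\|_2>\theta$. In both cases $\sum_{W_a}\|\gamma_e\|_2\ge\theta$. As $|W_a|\le T$, this implies $\sum_{W_a}\|\gamma_e\|_2^2\ge\theta^2/T$.
\end{proof}

Part 1 is an $\ell_\infty$ bound, so we can pair it with the $\ell_1$ bound on $\alpha^*$.

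\begin{lemma}
\label{lem:energy}
No edge overflows $H$ times, and
\begin{equation}
\label{eq:energy}
4\sum_{\text{steps}}\sum_eJ_e(p_e)+\sum_{\text{overflows}}\frac{\theta^2}T\le12\,\theta H\Lambda kt,
\end{equation}
where $T$ is the value of $T_e$ just before the overflow.
\end{lemma}

\begin{proof}
Sum Part 2 of Lemma~\ref{lem:maps} over an admissible run and expand the squares:
\[
4\sum_{\text{steps}}\sum_eJ_e(p_e)+\sum_{\text{steps}}\bigl(\|\gamma\|_2^2-\|\alpha\|_2^2\bigr)
=2\Bigl\langle\alpha^*,\sum_{\text{steps}}(\gamma-\alpha)\Bigr\rangle.
\]
By Lemma~\ref{lem:epoch}, the second sum on the left is at least $\sum_{\text{overflows}}\theta^2/T$. The right side is at most $2\|\alpha^*\|_1\cdot6\theta H$. So \eqref{eq:energy} holds for every admissible run.

An $H$-th overflow in the last step of such a run would by itself contribute $\theta^22^{H-1}/T_0\ge13\,\theta H\Lambda kt$, which is impossible. By induction on the number of steps, the whole run is admissible.
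\end{proof}

The first term of \eqref{eq:energy} controls the error, and the second controls the running time.

\begin{proof}[Proof of Theorem~\ref{thm:recenter}]
Let $\bar p_e<1$ be the average of $p_e$ over the $RT_0$ steps. By convexity and \eqref{eq:energy},
\[
\sum_eJ_e(\bar p_e)\le\frac{3\theta H\Lambda kt}{RT_0}=\frac3{64}kt^2.
\]
Part 3 of Lemma~\ref{lem:maps} and Part 1 of Lemma~\ref{lem:epoch} give
\[
\Bigl|\sum_SM_{eS}\bar z_S-\bar p_e\Bigr|\le\frac{h\cdot6\theta H}{RT_0}=\frac{6ht}{64\Lambda}\le\frac t{128}.
\]
So the output multiplies the slack of $e$ by $1-\hat p_e$, where
\[
\hat p_e=\tfrac{31}{32}\sum_SM_{eS}\bar z_S=\tfrac{31}{32}\bar p_e+\tfrac1{32}\xi_e
\qquad\text{and}\qquad|\xi_e|\le t/4.
\]
We use only that $|\xi_e|\le t/2$. It implies $\hat p_e<1$, so the new slacks are positive. It also implies $\Delta(1-\xi_e,1)\le t^2/2\le\frac12$, so \eqref{eq:triangle} gives $J_e(\xi_e)\le\frac52J_e(0)+t^2$. By convexity again,
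\[
\sum_eJ_e(\hat p_e)\le\frac3{64}kt^2+\frac1{32}(10kt^2+kt^2)\le\frac12kt^2.
\]

We turn to the running time. Let $T_e^{\mathrm{end}}$ be the final value of $T_e$. Each overflow doubles $T_0/T_e$, so \eqref{eq:energy} yields
\[
\sum_e\frac{T_0}{T_e^{\mathrm{end}}}=k+\sum_{\text{overflows}}\frac{T_0}T\le13H\Lambda k.
\]
Edge $e$ has at most $RT_0/T_e^{\mathrm{end}}$ complete windows and at most $H$ others. The total number of windows is thus $O(RH\Lambda k)=O(k\Lambda^2\log^2n)$.

It remains to handle each window in $O(h\log n)$ time. Each set $S$ stores $z_S$, the step at which it last changed, and the sums $Z_S=\sum z_S$ and $Z^+_S=\sum|z_S|$ up to that step. The current values of both sums can then be read in constant time. Each line records their values at the start of its window. Since $\beta_e$ is constant during a window, $Q_e$ can be computed from these records in $O(h)$ time.

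Test (i) fires for $(e,S)$ when $Z^+_S$ reaches its recorded value plus $\theta/|M_{eS}|$. Each set keeps these thresholds in a heap. One division gives the step at which the smallest will be reached if $z_S$ does not change. A global heap holds these steps and the scheduled ends of all windows, and the algorithm jumps to the earliest of them. Ending a window changes at most $2h$ entries of $\beta$. Each change updates one $z_S$ in constant time and needs $O(1)$ heap operations. The changes take effect in the next step, so windows that end together can be processed in any order.

The total time is $O(k\Lambda^2h\log^3n)$. Appendix~\ref{sec:precision} shows that $O(\log n)$ bits per number suffice.
\end{proof}

\section{Comments / Future Work}
\label{sec:comments}

The iteration has an electrical reading. Each edge is a nonlinear resistor and each set of the basis is a lossless junction. They are joined by delay lines, which carry the waves $\alpha$, $\beta$ and $\gamma$. Averaging and emptying a line can only remove energy, so the delays need no coordination. The overflow rule keeps the content of each line at $O(\theta)$, and so the averaged signals nearly obey the circuit laws.

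Figure~\ref{fig:summary} lists the costs of the components. Only the two middle rows contain a polynomial overhead.

\begin{figure}[ht]
\centering
\begin{tabular}{|l|c|c|}
\hline
Procedure & Number of calls & Cost per call\\
\hline\hline
\textsc{Recenter} & $O(\log^2n)$ & $\Ot(m+n)$\\
Replacing the graph by stars & $O(\log^2n)$ & $\Ot(m+n^{1+2\delta})$\\
Cut basis of the star graph & $O(\log^2n)$ & $\Ot(n^{1+\delta})$\\
Rounding the flow & $1$ & $\Ot(m+n)$\\
\hline
\end{tabular}
\caption{Components of the algorithm, with $\delta=\epsilon/3$.}
\label{fig:summary}
\end{figure}

We have not obtained deterministic nearly-linear time on sparse graphs. Lemma~\ref{lem:outer} and Theorem~\ref{thm:recenter} reduce that question to a static one: it would suffice to build a cut basis with polylogarithmic parameters in deterministic $\Ot(m)$ time. Our recursion in Appendix~\ref{sec:sparsify} loses a polylogarithmic factor per level, so it can afford only a constant number of levels.

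Less than a full cut basis may be enough. The proof of Lemma~\ref{lem:maps} needs a short representation of only one vector, $x^*$. It would be interesting to know whether suitable cuts can be found during the iteration itself.

\appendix

\section{Constructing Cut Bases}
\label{sec:basis}

Following \cite{LRW25,FLL26}, we build a sequence of partitions whose boundaries shrink geometrically. Each one comes from a decomposition with respect to the previous boundary, followed by a trimming step as in \cite{SW19}.

\begin{proof}[Proof of Lemma~\ref{lem:basis}]
Let $\cP_0$ be the partition of $V$ into singletons. Given $\cP_i$, let $\mu_i(v)$ be the weight of the edges at $v$ that join different cells of $\cP_i$.

\medskip\noindent\textbf{One level.}
Suppose that $\mu=\mu_{i-1}$ is not zero. By Theorem~\ref{thm:decomp}, compute a $(\frac1{16},\kappa)$-decomposition $\cD_i$ of $(G,\mu)$, where $1\le\kappa\le\log^{O(1)}n$. Let $\sigma(v)$ be the weight of the edges at $v$ that join different parts, so $\sigma(V)\le\mu(V)/8$. Let $w'(X,X')$ be the weight of the edges between $X$ and $X'$ that lie inside parts. Choose $A=A_i$ to minimize
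\[
\Phi(A)=w'(A,V\setminus A)+\mu(A)/4-\sigma(A).
\]
This is a minimum cut problem, with capacity $\sigma(v)$ from the source to $v$ and capacity $\mu(v)/4$ from $v$ to the sink. After multiplying all capacities by $4$, Theorem~\ref{thm:mincut} applies. Since $\Phi(A)\le\Phi(\emptyset)=0$, we have $\mu(A)\le\mu(V)/2$.

Call the nonempty sets $D\setminus A$, for $D\in\cD_i$, the \emph{clusters}. The cells of $\cP_i$ are the clusters and the nonempty sets $K\cap A$ with $K\in\cP_{i-1}$.

For $v\notin A$, let $\nu(v)=\sigma(v)+w'(\{v\},A)$ be the weight of the edges at $v$ that leave its cluster. Put $\nu=0$ on $A$. For $X\subseteq V\setminus A$, the inequality $\Phi(A\cup X)\ge\Phi(A)$ reads
\[
\nu(X)\le\mu(X)/4+w'\bigl(X,V\setminus(A\cup X)\bigr).
\]
Integrating over the level sets of a function $f\ge0$ gives
\begin{equation}
\label{eq:trim}
\ip\nu f\le\frac14\sum_{v\notin A}\mu(v)f(v)+\TV_{\mathrm{in}}(f),
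\end{equation}
where $\TV_{\mathrm{in}}$ counts only the edges inside clusters.

Outside $A$ we have $\mu_i=\nu$. For $v\in A$, the value $\mu_i(v)$ is at most $\mu(v)$ plus the weight of the edges from $v$ to $V\setminus A$. On such an edge $uv$, use $f(v)\le f(u)+|f(u)-f(v)|$. With \eqref{eq:trim}, every $f\ge0$ satisfies
\begin{align}
\ip{\mu_i}f&\le\sum_{v\in A}\mu(v)f(v)+2\ip\nu f+\TV(f)\notag\\
&\le\sum_{v\in A}\mu(v)f(v)+\frac12\sum_{v\notin A}\mu(v)f(v)+3\TV(f).
\label{eq:transfer}
\end{align}
Taking $f=1$ gives $\mu_i(V)\le\frac34\mu_{i-1}(V)$. The weights are integers, so $\mu_L=0$ for some $L=O(\log n)$. As $G$ is connected, $\cP_L=\{V\}$.

\medskip\noindent\textbf{The basis.}
For $i=1,\dots,L$, take all cells of the common refinement of $\cP_{i-1}$ and $\cP_i$, omitting $V$ itself. Each vertex lies in at most $L$ of these sets, and the construction takes $\Ot(Nn^\delta)$ time.

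Fix $x\in\R^V$ and put $y_0=x$. For $v\notin A_i$, let $y_i(v)$ be the center of $x$ on the part of $\cD_i$ containing $v$. For $v\in A_i$, let $y_i(v)=y_{i-1}(v)$. Then $y_i$ is constant on the cells of $\cP_i$. Let $f_i$ equal $|x-y_i|$ outside $A_i$ and $0$ on $A_i$. By induction,
\[
|x-y_i|\le f_1+\dots+f_i.
\]

The decomposition gives $\ip{\mu_{i-1}}{f_i}\le\kappa\TV(x)$. At level $i$ we also have $\TV_{\mathrm{in}}(f_i)\le\TV(x)$, so \eqref{eq:trim} gives $\ip\nu{f_i}\le2\kappa\TV(x)$. Bounding $|f_i(u)-f_i(v)|$ by $f_i(u)+f_i(v)$ on the edges that leave clusters,
\[
\TV(f_i)\le\TV_{\mathrm{in}}(f_i)+\ip\nu{f_i}\le3\kappa\TV(x).
\]
By \eqref{eq:transfer}, each level increases the inner product with $f_i$ by at most $3\TV(f_i)$. Therefore
\[
\ip{\mu_l}{f_i}\le10L\kappa\TV(x)\qquad\text{for all }l\ge i-1.
\]

Now write $x=y_L+\sum_{i=1}^L(y_{i-1}-y_i)$. The vector $y_L$ is constant. The $i$-th term is constant on each cell $K$ of the $i$-th refinement, and we take its value there as the coefficient $z_K$. Since $\capa(K)\le\mu_{i-1}(K)+\mu_i(K)$, the cells of this refinement satisfy
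\[
\sum_K\capa(K)|z_K|\le\ip{\mu_{i-1}+\mu_i}{2(f_1+\dots+f_i)}\le40L^2\kappa\TV(x).
\]
Summing over $i$ gives $\Gamma=40L^3\kappa$.
\end{proof}

\section{Deterministic Sparsification}
\label{sec:sparsify}

We first speed up Theorem~\ref{thm:decomp} for unweighted graphs when $\mu$ is the degree. As in \cite{CGL20}, we split the vertices into $n^\delta$ classes and recurse on each class. The graph on a class is obtained without computing any flow. It is made of two-step paths selected by an explicit expander, as in derandomized squaring \cite{RV05}.

\begin{lemma}
\label{lem:fast}
Fix $\delta>0$ and $0<\eta\le1$. For an unweighted multigraph $G$ with $O(n)$ vertices and $m'\le n^{O(1)}$ edges, an $(\eta,\log^{O(1)}n)$-decomposition of $(G,\deg)$ can be computed deterministically in $\Ot(m'+n^{1+2\delta})$ time.
\end{lemma}

\begin{proof}
Loops are allowed and count twice in the degree. View each edge as two opposite \emph{darts}. Then $\deg(v)$ is the number of darts with head $v$, and there are $\deg(V)$ darts in all. Let $q=\lceil n^\delta\rceil$. We give a recursive algorithm for graphs with at most $q^a$ vertices. A graph with one vertex or no edges is split into singletons.

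Otherwise split $V$ arbitrarily into at most $q$ classes $V_i$, each of size at most $q^{a-1}$. For each $u\in V$ and each class, let $E_{u,i}$ be the set of darts from $u$ into $V_i$. On each nonempty $E_{u,i}$ place the expander of Fact~\ref{fact:expander}. For every expander edge between darts $u\to v$ and $u\to v'$, put an edge $vv'$ in a graph $G_i$ on $V_i$. By regularity and the triangle inequality,
\begin{equation}
\label{eq:square}
\deg_{G_i}(v)=d_0\deg(v),
\qquad
\sum_i\TV_{G_i}(x)\le2d_0\TV_G(x).
\end{equation}

Recursively compute $(\eta',\kappa')$-decompositions of the graphs $G_i$ with respect to their degrees, where $\eta'=\eta/(4d_0)$. Call their parts \emph{blocks}, and let $K(v)$ be the block of $v$. For each nonempty $E_{u,i}$, let $K(u,i)$ be a block that contains the heads of the most darts of $E_{u,i}$. Call those darts \emph{good} and the others \emph{bad}.

The darts that enter any other block form at most half of $E_{u,i}$. So at least as many expander edges leave this set of darts as it has members. Each such edge joins two blocks in $G_i$ and is counted at most twice. The number of bad darts is thus at most $2\eta'd_0\deg(V)=\eta\deg(V)/2$.

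Form a weighted graph $G'$ whose vertices are $V$ and the blocks. Join each $v$ to $K(v)$ with weight $\deg(v)$, omitting edges of weight zero. Join $u$ to $K(u,i)$ with weight equal to the number of good darts in $E_{u,i}$. This graph has at most $(q+1)|V|$ edges. Let $\mu$ be $\deg$ on $V$ and $0$ on the blocks. Compute an $(\eta/2,\kappa'')$-decomposition of $(G',\mu)$ by Theorem~\ref{thm:decomp}, and return its restriction to $V$.

If an edge $uv$ of $G$ is cut, then either the dart $u\to v$ is bad, or one of the two edges on its path $u,K(v),v$ in $G'$ is cut. The weight of an edge of $G'$ is at least the number of good darts whose paths use it. So at most $\eta\deg(V)$ edges of $G$ are cut.

Given $x\in\R^V$, extend it to $x'$ by giving each block its center. By \eqref{eq:square},
\[
\sum_v\deg(v)\,|x(v)-x'(K(v))|\le2\kappa'\TV_G(x).
\]
This bounds the contribution to $\TV_{G'}(x')$ of the first kind of edge. The second kind contributes the sum of $|x(u)-x'(K(v))|$ over the good darts $u\to v$. By the triangle inequality this is at most $(2+2\kappa')\TV_G(x)$. So we have an $(\eta,\kappa)$-decomposition with $\kappa=\kappa''(4\kappa'+2)$.

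The recursion has constant depth $O(1/\delta)$. Hence every value of $\eta$ in it is a constant, and $\kappa=\log^{O(1)}n$. At each depth the graphs have disjoint vertex sets and $O(m')$ edges in total. The graphs $G'$ at one depth have total size $O(nq)$, so decomposing them costs $O(nq\cdot n^\delta)$. All remaining work is sorting and scanning.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sparsify}]
Treat each of the $O(\log n)$ edge weights $w$ separately. Let $F$ be the unweighted graph of the edges with that weight, and apply Lemma~\ref{lem:fast} to $F$ with $\eta=\frac14$. For each part of positive total degree add a new vertex to $\tilde G$, and join it to each $v$ in the part with weight $w\deg_F(v)$, omitting edges of weight zero. Delete from $F$ all edges inside parts, and repeat. At most half of the edges survive a round, so $O(\log n)$ rounds empty $F$. Each round adds $O(n)$ edges to $\tilde G$, which gives the bounds on size and time.

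Whatever value an extension takes at a new vertex, the triangle inequality bounds the total variation on the edges deleted from its part by that on its star. This proves Part 1. It also shows that $\tilde G$ is connected, since $G$ is connected and every new vertex has a neighbor in $V$.

For Part 2, give each new vertex the center of $x$ on its part. The stars of one round then contribute at most $w\cdot\log^{O(1)}n\cdot\TV_F(x)\le\log^{O(1)}n\cdot\TV_G(x)$. There are $O(\log^2n)$ rounds in all.
\end{proof}

\section{Finite Precision}
\label{sec:precision}

Run \textsc{Recenter} in fixed-point arithmetic. For the analysis, let $\alpha$ be the vector that is actually stored, and let $p,\beta,z,\gamma$ be the exact values that \eqref{eq:edge} and \eqref{eq:set} assign to it. Lemma~\ref{lem:maps} holds for every $\alpha$, so it is unaffected.

The number $j(p_e)$ is the root in $(-1,\infty)$ of the increasing function $j/(1+j)+\ell_ej-\sum_S\alpha_{eS}$. Its absolute value is at most $|\sum_S\alpha_{eS}|$. Bisection finds it within any inverse polynomial in $O(\log n)$ operations, which fits in the time allowed for a window. The other formulas have polynomially bounded coefficients. Their operands are polynomially bounded by \eqref{eq:held} and \eqref{eq:step}, and each running sum has polynomially many terms. So for any constant $C'$, using $O(\log n)$ bits keeps the computed $\beta$, $z$ and running sums within $n^{-C'}$ of their exact values.

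The schedule is then perturbed in two ways. A newly stored $\alpha_e$ may differ slightly from the exact window average, and the overflow tests are applied to slightly inaccurate sums. The proof of Lemma~\ref{lem:epoch} only adds such quantities over the windows of the actual run. It never compares that run with an exact one, so the errors add and are not amplified. The bounds in Lemma~\ref{lem:epoch} and in \eqref{eq:energy}, and each $\xi_e$, change by at most $n^{-C'+O(1)}$.

Since $t\ge n^{-O(1)}$, a large enough $C'$ fits these errors into the margins of Section~\ref{sec:recenter}. The definition of $H$ has $13$ where \eqref{eq:energy} has $12$. We proved $|\xi_e|\le t/4$ and used only $|\xi_e|\le t/2$. We proved an error of at most $kt^2/2$, while Definition~\ref{def:recenter} allows $kt^2$. Finally, the potentials are stored with $O(\log n)$ binary digits and $\tau$ is a power of two, so the slacks and the doublings in Section~\ref{sec:using} are computed exactly.

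\end{document}
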